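\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bff}{\mathbf f}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Sharp decay for trilinear oscillatory integrals]
{Sharp $L^2$ Decay for Trilinear Oscillatory Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christ proved that trilinear oscillatory integral forms on $\R^3$ decay on
$L^2\times L^2\times L^2$ at some rate $\lambda^{-\gamma}$ with
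$\gamma>\frac12$, provided that the phase is analytic, is not rank one
degenerate, and has nowhere vanishing mixed second derivatives. We show that
for an arbitrary smooth phase, such decay holds near a point if and only if
three associated vector fields satisfy the bracket condition there. The norm
is then comparable to $\lambda^{-\frac12-\frac1{2k+6}}$, where $k$ is the order
to which an explicit function vanishes along these vector fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\phi$ be real-valued and $C^\infty$ in an open set $U\subset\R^3$, and let
$\eta\in C_0^\infty(U)$. This paper concerns the forms
\[
T_\lambda^{\phi,\eta}(\bff)=\int_{\R^3}e^{i\lambda\phi(x)}\,\eta(x)
\prod_{j=1}^3f_j(x_j)\,dx,\qquad\lambda>0,
\]
and the inequalities
\begin{equation}\label{ineq}
|T_\lambda^{\phi,\eta}(\bff)|\lesssim\lambda^{-\gamma}\prod_{j=1}^3\|f_j\|_{L^p}.
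\end{equation}
The norm of the form on $L^2\times L^2\times L^2$ is written
$\|T_\lambda^{\phi,\eta}\|$. We abbreviate
\[
A=\phi_{23},\qquad B=\phi_{13},\qquad C=\phi_{12}.
\]
Subscripts on $\phi,A,B,C$ denote partial derivatives.

\subsection{Background}
If $A,B,C$ have no common zero, then H\"ormander's bilinear theorem \cite{H73}
gives \eqref{ineq} with $p=2$ and $\gamma=\frac12$. Christ
\cite[Theorem 4.1]{Christ} went beyond this exponent. He calls an analytic
phase \emph{rank one degenerate} if, for some piece $H$ of analytic
hypersurface and some locally defined analytic functions $h_j$, the gradient
of $\phi-\sum_jh_j(x_j)$ vanishes on $H$. His theorem states that
\eqref{ineq} holds with $p=2$ and some $\gamma>\frac12$ if $\phi$ is analytic,
is not rank one degenerate, and satisfies the auxiliary hypothesis that none
of $A,B,C$ vanishes anywhere. The exponent is not specified. A variant for
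smooth phases, under the same auxiliary hypothesis, is stated in
\cite[\S5]{Christ}. The theorem implies a Sobolev smoothing inequality for
curved $3$-webs. Related smoothing inequalities were developed in
\cite{CDR,HL}.

Sharp $L^2$ exponents are known for the forms of convolution type
\begin{equation}\label{conv}
\iint e^{i\lambda S(x,y)}f_1(x+y)f_2(x)f_3(y)\,\eta(x,y)\,dx\,dy,
\end{equation}
whose power decay goes back to \cite{CLTT}. If
$\partial_x\partial_y(\partial_x-\partial_y)S$ vanishes to order $k$, the norm
of \eqref{conv} is comparable to $\lambda^{-1/(2k+6)}$. This is due to Li
\cite{Li} for $k=0$, to Xiao \cite{Xiao} for analytic $S$, and to Deng, Shi
and Yan \cite{DSY} for smooth $S$. These are the closest earlier results known
to us. They rely on the linear structure of \eqref{conv} and, for $k>0$, on
resolution of singularities in the plane. For \eqref{conv} with bounded
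functions, see \cite{GX}.

\subsection{Three questions}

\begin{question}\label{q1}
For which smooth phases does \eqref{ineq} hold with $p=2$ and some
$\gamma>\frac12$?
\end{question}

\begin{question}\label{q2}
For each such phase, what is the optimal $\gamma$, and is it attained?
\end{question}

\begin{question}\label{q3}
For analytic phases that are not rank one degenerate, is it enough that one of
$A,B,C$ vanish nowhere?
\end{question}

It is suggested in \cite[\S4]{Christ} that the answer to Question~\ref{q3} is
affirmative when the other two derivatives are not identically zero.

\subsection{Content of paper}
We answer all three questions. Introduce the vector fields
\[
X_1=C\partial_3-B\partial_2,\qquad X_2=A\partial_1-C\partial_3,\qquad
X_3=B\partial_2-A\partial_1,
\]
and the function $P=\det(X_1,X_2,[X_1,X_2])$. Since
$X_1\times X_2=(BC,CA,AB)$ and $[X_1,X_2]=(X_1A,X_2B,X_3C)$,
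\begin{equation}\label{P}
P=A^2(CB_1-BC_1)+B^2(AC_2-CA_2)+C^2(BA_3-AB_3).
\end{equation}
For a word $w=(i_1,\dots,i_r)$ of length $|w|=r\ge0$, let
$X_w=X_{i_1}\cdots X_{i_r}$. Put
\[
M_k=\sum_{|w|\le k}|X_wP|,\qquad \gamma_k=\frac12+\frac1{2k+6}.
\]
The \emph{type} of $\phi$ at $x$ is the least $k$ for which $M_k(x)>0$. It is
infinite if there is no such $k$.

Theorem~\ref{main} shows that near a point of type $k$ the norm is comparable
to $\lambda^{-\gamma_k}$, and that near a point of infinite type no exponent
above $\frac12$ is possible. Neither analyticity nor an auxiliary hypothesis is
assumed. The answer to Question~\ref{q3} is negative for $p=2$
(Example~\ref{ex:web}) and affirmative for every $p>2$ (Theorem~\ref{thm:p}).
We also find the optimal $L^2$ Sobolev exponent for every smooth web whose
curvature vanishes to finite order.

The upper bound is proved by induction on $k$, as in van der Corput's lemma.
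The case $k=0$ (\S\ref{s:zero}) adapts Li's Cauchy--Schwarz argument. For the
inductive step (\S\ref{s:induction}) we decompose according to the distance to
a hypersurface, and rescale the pieces so that their type drops. The rescaled
vector fields may be nearly integrable, and this is corrected in
\S\ref{s:thin} by a canonical transformation and a second rescaling.

Several ideas are borrowed. Dyadic decomposition near a degeneracy, combined
with almost orthogonality, is the method of Phong and Stein \cite{PS}. The use
of brackets of vector fields tangent to the fibers of projections follows
Seeger \cite{Seeger} and Tao and Wright \cite{TW}. Our rescalings are modelled
on those of Nagel, Stein and Wainger \cite{NSW}. Straightening by canonical
transformations is familiar from subelliptic estimates
\cite[Chapter 27]{Hbook}. The iteration in \S\ref{s:lower} resembles
Varchenko's construction of adapted coordinates \cite{Var}.

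\section{Examples}

\begin{example}\label{ex:conv}
Let $\phi=x_1(x_2+x_3)+S(x_2,x_3)$. Integration in $x_1$ produces
$\lambda^{-1/2}$ times a form \eqref{conv}. Here
$P=(\partial_3-\partial_2)\partial_2\partial_3S$, and the type is the ordinary
order of vanishing of $P$, in agreement with \cite{Li,Xiao,DSY}.

If $S=x_2x_3+c(x_2-x_3)^{k+3}$ with $c\ne0$ small, then Christ's hypotheses
hold on $[0,1]^3$ and the maximal type is $k$. So every $\gamma_k$ occurs as
the optimal exponent in his theorem.
\end{example}

\begin{example}
Let $\phi=x_1x_2+x_1x_3^n+x_2x_3^m$ with $1\le n<m$. Then
$P=mn(m-n)x_3^{m+n-3}$, and the optimal exponent near the origin is
$\frac12+\frac1{2(m+n)}$. If $n\ge2$, two of the three mixed derivatives
vanish at the origin.
\end{example}

\begin{example}\label{ex:web}
If $\phi=x_3\varphi(x_1,x_2)$ and $\partial_1\varphi\,\partial_2\varphi\neq0$,
then
\begin{equation}\label{Pweb}
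P=x_3(\partial_1\varphi)^2(\partial_2\varphi)^2\,
\partial_1\partial_2\log|\partial_2\varphi/\partial_1\varphi|.
\end{equation}
Take $\varphi=x_1+x_2+x_1^2x_2$, near $[0,1]^3$. Then $A$ and $B$ vanish
nowhere, $C\not\equiv0$, and $P=-2x_3(1+x_1^2)^2$. By Lemma~\ref{l:rankone}
below, rank one degeneracy could occur only on the plane $x_3=0$. It does not
occur there, since $\phi_3=\varphi$ is not locally constant on that plane.

Now let $f_1,f_2$ be the indicator function of $[0,1]$ and $f_3$ that of
$[0,c/\lambda]$, with $c$ small. They show that the $L^2$ norm of the form
over $[0,1]^3$ is $\gtrsim\lambda^{-1/2}$. Thus Question~\ref{q3} has a
negative answer for $p=2$.
\end{example}

\section{Nondegeneracy and curvature}

Let $\pi_j(x)=(x_j,\phi_j(x))\in\R^2$. Contraction with the volume form gives
\begin{equation}\label{contract}
X_j\lrcorner\,dx=dx_j\wedge d\phi_j,\qquad X_1+X_2+X_3=0.
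\end{equation}
Hence $X_j$ is divergence free and annihilates $\pi_j$. A permutation of the
coordinates permutes the $X_j$ up to sign, and changes $P$ at most by a sign.

A \emph{bracket} is an iterated commutator of the $X_j$. The $X_j$ themselves
are the brackets of length $1$. The \emph{bracket condition} holds at $x$ if
the brackets span $\R^3$ at $x$. A \emph{determinant} is a function
$\det(Z,Z',Z'')$ formed from three brackets, and its length is the sum of
their lengths. Because $X_j$ is divergence free,
\begin{multline}\label{leibniz}
X_j\det(Z,Z',Z'')=\det([X_j,Z],Z',Z'')\\
+\det(Z,[X_j,Z'],Z'')+\det(Z,Z',[X_j,Z'']).
\end{multline}
So $X_wP$ is a sum of determinants of length $|w|+4$. This proves one half of
the next statement. The other half is proved in \S\ref{s:lower}.

\begin{proposition}\label{p:bracket}
A smooth phase has finite type at $x$ if and only if the bracket condition
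holds at $x$.
\end{proposition}

\begin{lemma}\label{l:rankone}
Let $\phi$ be analytic and let $H$ be a connected analytic surface. If $\phi$
is rank one degenerate on $H$, then every $X_j$ is tangent to $H$, and so
$P=0$ on $H$. Conversely, if every $X_j$ is tangent to $H$ and no coordinate
is constant on $H$, then $\phi$ is rank one degenerate on a piece of $H$.
\end{lemma}

\begin{proof}
By \eqref{contract}, $X_j$ is tangent to $H$ exactly when $dx_j\wedge d\phi_j$
restricts to zero on $H$. This holds if $\phi_j=h_j'(x_j)$ on $H$. Conversely,
near a point at which $dx_j|_H\neq0$, it implies that $\phi_j|_H$ is an
analytic function of $x_j$.
\end{proof}

The idea of detecting rank one degeneracy by an integrability condition is in
\cite[\S16]{Christ}. The relation displayed there involves the first two of
the three terms in \eqref{P}.

\section{Formulations of results}

\begin{theorem}\label{main}
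Let $\phi\in C^\infty(U)$ be real-valued, let $\eta\in C_0^\infty(U)$, and let
$k\ge0$ be an integer.
\begin{enumerate}
\item[(a)] If the type is at most $k$ at every point of $\supp\eta$, then
\[
\|T_\lambda^{\phi,\eta}\|\lesssim\lambda^{-\gamma_k}\quad\text{for all }\lambda>0.
\]
The constant is uniform if $\phi$ and $\eta$ range over bounded subsets of
$C^\infty(U)$, $\supp\eta$ stays in a fixed compact set, and $M_k$ has a fixed
positive lower bound on $\supp\eta$.
\item[(b)] If the type is at least $k$, possibly infinite, at some point where
$\eta\ne0$, then
\[
\|T_\lambda^{\phi,\eta}\|\gtrsim\lambda^{-\gamma_k}\quad\text{for all large }\lambda.
\]
\end{enumerate}
\end{theorem}

The type is upper semicontinuous, and $\gamma_k\to\frac12$. Together with
Proposition~\ref{p:bracket}, the theorem therefore answers Questions~\ref{q1}
and~\ref{q2}.

\begin{corollary}
Let $\phi$ be smooth near $x^0$. Let $\eta$ be supported sufficiently near
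$x^0$, with $\eta(x^0)\ne0$. Then \eqref{ineq} holds with $p=2$ and some
$\gamma>\frac12$ if and only if the bracket condition holds at $x^0$. In that
case $\|T_\lambda^{\phi,\eta}\|\asymp\lambda^{-\gamma_k}$ as
$\lambda\to\infty$, where $k$ is the type at $x^0$.
\end{corollary}

In particular, the exponent is $\frac23$ where $P\neq0$, and no phase does
better on $L^2$. Christ's theorem takes the following sharp form.

\begin{corollary}\label{c:christ}
Let $\phi$ be analytic and not rank one degenerate in a neighborhood of
$[0,1]^3$, and suppose that $ABC\ne0$ on $[0,1]^3$. Then the maximum $k$ of the
type over $[0,1]^3$ is finite, and
\[
\Big|\int_{[0,1]^3}e^{i\lambda\phi(x)}\prod_jf_j(x_j)\,dx\Big|
\lesssim\lambda^{-\gamma_k}\prod_j\|f_j\|_2 .
\]
If the maximum is attained in $(0,1)^3$, the exponent is optimal.
\end{corollary}

\begin{theorem}\label{thm:p}
Let $\phi$ be analytic and not rank one degenerate in $U$. Suppose that
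$A,B,C$ have no common zero in $\supp\eta$. Then for each $p>2$, the inequality
\eqref{ineq} holds with some $\gamma>\frac12$.
\end{theorem}

Rank one nondegeneracy is necessary for this conclusion, by
\cite[Proposition 3.1]{Christ}. The last result sharpens the $L^2$ case of
\cite[Theorem 4.2]{Christ}, and allows the curvature to vanish.

\begin{corollary}\label{c:web}
Let $\varphi_1,\varphi_2,\varphi_3$ be smooth real functions with pairwise
independent gradients near the support of $\eta\in C_0^\infty(\R^2)$. Suppose
that the curvature of their web vanishes to order at most $k$ at each point of
$\supp\eta$. Then, with $s=1/(2k+6)$,
\[
\Big|\int\eta\prod_j(f_j\circ\varphi_j)\Big|
\lesssim\|f_1\|_2\|f_2\|_2\|f_3\|_{H^{-s}}
\quad\text{for all }f_j\in L^2.
\]
This fails for every larger $s$ if the order is exactly $k$ at a point where
$\eta\neq0$.
\end{corollary}

\section{Reductions}

The induction requires uniformity, so we work with families of data that are
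bounded in $C^\infty$. Implicit constants depend only on the bounds for the
family, on the lower bounds in the hypotheses, and on any word, bracket or
multi-index in question. ``Near'' means within a distance that is bounded
below in the same sense. A partition of unity always allows us to assume that
$\eta$ is supported near a given point. We use the following standard facts.

\smallskip
\noindent\textbf{(R1)} Multiplying $\eta$ by a function bounded in $C^\infty$
increases the norm by at most a bounded factor, for any Lebesgue exponents. To
see this, expand the function in a Fourier series.

\smallskip
\noindent\textbf{(R2)} Adding functions of single coordinates to $\phi$ changes
neither the norm nor the $X_j$. On a box centered at the origin we may thus
\emph{normalize} $\phi$ to vanish on the coordinate axes. A normalized phase is
bounded in $C^\infty$ if $A,B,C$ are.

\smallskip
\noindent\textbf{(R3)} If $|\psi_{ts}|\gtrsim1$ on the support of
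$\zeta\in C_0^\infty(\R^2)$, the operator with kernel
$e^{i\lambda\psi(t,s)}\zeta(t,s)$ has norm $O(\lambda^{-1/2})$ on $L^2$
\cite{H73}. Hence $\|T_\lambda^{\phi,\eta}\|\lesssim\lambda^{-1/2}$ whenever
$|A|+|B|+|C|\gtrsim1$ on $\supp\eta$.

\smallskip
\noindent\textbf{(R4)} Let $L(v)=q+(\ell_1v_1,\ell_2v_2,\ell_3v_3)$, let $s>0$,
and put $r=\ell_1\ell_2\ell_3/s$. Let $\tilde\phi$ be the normalization of
$s^{-1}\phi\circ L$, and let $\tilde\eta=\eta\circ L$. Then
\[
\|T_\lambda^{\phi,\eta}\|=(\ell_1\ell_2\ell_3)^{1/2}
\|T_{s\lambda}^{\tilde\phi,\tilde\eta}\|,\qquad L_*\tilde X_j=rX_j .
\]
A determinant of length $d$ is therefore multiplied by $r^{d-1}/s$.

\smallskip
\noindent\textbf{(R5)} Let $\ell>0$ be Lipschitz on a cube in $\R^d$, with
bounded Lipschitz constant, and let $c>0$ be small. There are points $u_\nu$
with $|u_\nu-u_\mu|\gtrsim\ell(u_\nu)+\ell(u_\mu)$ for $\mu\ne\nu$, and a
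partition of unity $\{\chi_\nu\}$, such that $\chi_\nu$ is supported in
$|u-u_\nu|\le c\ell(u_\nu)$ and
$\partial^\alpha\chi_\nu=O(\ell(u_\nu)^{-|\alpha|})$. See
\cite[\S1.4]{Hbook}.

\smallskip
\noindent\textbf{(R6)} Let $\eta=\sum_\nu\eta_\nu$ and fix $f_3$ with
$\|f_3\|_2=1$. Let $\cS_\nu:L^2(dx_1)\to L^2(dx_2)$ have kernel
$\int e^{i\lambda\phi}\eta_\nu f_3\,dx_3$. The Cotlar--Stein lemma
\cite[Chapter VII]{Stein} gives
\[
\Big\|\sum_\nu\cS_\nu\Big\|\le\sup_\nu\sum_\mu
\max\big(\|\cS_\mu^*\cS_\nu\|,\|\cS_\mu\cS_\nu^*\|\big)^{1/2}.
\]
Suppose that the projection of $\supp\eta_\nu$ to the $(x_1,x_3)$ plane lies in
a product of intervals of area $m_\nu$. Estimating the Hilbert--Schmidt norm
gives
\begin{equation}\label{HS}
\|\cS_\mu^*\cS_\nu\|\le(m_\mu m_\nu)^{1/2}\sup
\Big|\int e^{i\lambda(\phi(x)-\phi(x'))}\eta_\nu(x)\overline{\eta_\mu(x')}\,dx_2\Big|,
\end{equation}
where $x'=(x_1',x_2,x_3')$ and the supremum is over $x_1,x_3,x_1',x_3'$. The
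same holds for $\cS_\mu\cS_\nu^*$ with the indices $1$ and $2$ interchanged.

\smallskip
The next lemma allows $x_1$ to be replaced by a function of $\pi_1$. We call
this operation a \emph{canonical substitution}.

\begin{lemma}\label{l:subst}
Let $y(t,\xi)$ be smooth near $\pi_1(x^0)$. Put $z=y\circ\pi_1$ and
$J=\partial_1z$, and assume $|J(x^0)|\gtrsim1$. Let
$\Theta(x)=(z(x),x_2,x_3)$. There is a smooth phase $\phi^*$ near
$\Theta(x^0)$ whose vector fields are
\begin{equation}\label{Xstar}
X_j^*=\Theta_*(J^{-1}X_j),
\end{equation}
and which has the following property. If $\eta$ is supported near $x^0$ and
$\eta^*=\eta\circ\Theta^{-1}$, then each of $\|T_\lambda^{\phi,\eta}\|$ and
$\|T_\lambda^{\phi^*,\eta^*}\|$ is at most a constant multiple of the other,
plus $O(\lambda^{-1})$.
\end{lemma}

\begin{proof}
Assume first that $|y_\xi|\gtrsim1$. Choose $\psi(t,s)$ such that
$y(t,\psi_t(t,s))=s$. Then $\psi_{ts}=1/y_\xi$ and $\psi_{tt}=-y_t/y_\xi$.
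Write $x''=(x_2,x_3)$. The function $t\mapsto\phi(t,x'')-\psi(t,s)$ is
stationary exactly when $\Theta(t,x'')=(s,x'')$, and its second derivative
there is $J/y_\xi$. Let $\phi^*(s,x'')$ be the critical value.

We have $\phi_j^*\circ\Theta=\phi_j$ for $j=2,3$, and
$\phi_1^*\circ\Theta=-\psi_s(x_1,z)$. So $\Theta$ pulls
$dx_j\wedge d\phi_j^*$ back to $dx_j\wedge d\phi_j$ for $j=2,3$. It does so
also for $j=1$, because the three forms sum to zero. Since $\Theta$ has
Jacobian $J$, \eqref{Xstar} follows from \eqref{contract}.

Let $\zeta$ be a cutoff function equal to $1$ near $(x_1^0,z(x^0))$. By
stationary phase,
\[
\lambda^{1/2}\int e^{i\lambda(\phi(t,x'')-\psi(t,s))}\zeta(t,s)\eta(t,x'')\,dt
=e^{i\lambda\phi^*(s,x'')}(\omega\eta^*)(s,x'')+O(\lambda^{-1})
\]
uniformly, with $\omega$ smooth and $|\omega|\asymp1$. The operator with kernel
$\lambda^{1/2}e^{-i\lambda\psi}\zeta$ is uniformly bounded by (R3). Together
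with (R1), this proves one inequality.

For the other, note that $s\mapsto\phi^*(s,x'')+\psi(t,s)$ is stationary
exactly at $s=z(t,x'')$. Its second derivative there is $-1/(Jy_\xi)$, and its
critical value is $\phi(t,x'')$. So the same argument applies in reverse.

In general, first make the substitution associated with $\xi+Kt$, where $K$ is
a large constant. Here $\psi=ts-Kt^2/2$, so the new $\pi_1$ is
$(s,\sigma)=(\xi+Kt,-t)$. In these variables $y_\sigma=Ky_\xi-y_t$. Since
$|\nabla y|\gtrsim1$, this is bounded away from zero for one of two fixed
large values of $K$. The first case now applies, and the two Jacobians
multiply to $J$.
\end{proof}

By \eqref{Xstar}, $P^*\circ\Theta=J^{-3}P$. Moreover, each bracket for either
phase is a linear combination, with smooth coefficients, of brackets of no
greater length for the other. The same is true of the functions $X_wP$. In
particular, canonical substitutions preserve the type and the bracket
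condition.

\section{Adapted phases and the lower bound}\label{s:lower}

We work at the origin, with $\phi$ normalized and $C_0=C(0)\ne0$. Let $n\ge1$
be the least integer such that $\partial_3^{n-1}(A,B)(0)\ne0$, or $n=\infty$ if
there is none. If $n$ is finite, interchange $x_1$ and $x_2$ if necessary so
that $\partial_3^{n-1}B(0)\neq0$.

For an integer $m\ge n$, give $(x_1,x_2,x_3)$ the weights $(m,n,1)$. The
\emph{order} of a function is the least weighted degree occurring in its
Taylor series. The function $B$ has order $n-1$, with leading part
$\hat B=\beta x_3^{n-1}$ and $\beta\neq0$.

Call $\phi$ \emph{$m$-adapted} if $A$ has order at least $m-1$. This is
automatic for $m=n$. If $\phi$ is $m$-adapted, let $\hat A(x_2,x_3)$ be the
part of $A$ of degree $m-1$. Each $X_j$ then lowers orders by at most $1$. Its
leading part $\hat X_j$ is obtained by replacing $(A,B,C)$ with
$(\hat A,\hat B,C_0)$.

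\begin{lemma}\label{l:adapted}
Let $\phi$ be $m$-adapted. Then either the type at $0$ equals $m+n-3$, or a
canonical substitution makes $\phi$ $(m+1)$-adapted without changing $n$.
\end{lemma}

\begin{proof}
By \eqref{P}, the function $P$ has order at least $m+n-3$, and its part of that
degree is
\[
\hat P=C_0^2(\hat B\,\partial_3\hat A-\hat A\,\partial_3\hat B)
-C_0\hat B^2\partial_2\hat A=C_0\hat B^2\,\hat X_1(\hat A/\hat B).
\]
So $X_wP(0)=0$ for $|w|<m+n-3$, and $X_wP(0)=\hat X_w\hat P(0)$ for
$|w|=m+n-3$.

Suppose $\hat P\ne0$. On functions of $(x_2,x_3)$ we have
$\hat X_2=-C_0\partial_3$ and $\hat X_3=\hat B\partial_2$. Thus $\partial_2$ is
a multiple of a bracket of length $n$ in these two fields. Some derivative
$\partial_2^i\partial_3^j\hat P(0)$ with $ni+j=m+n-3$ is nonzero. Hence the
type is $m+n-3$.

Suppose $\hat P=0$. If $\hat A=0$, then $\phi$ is already $(m+1)$-adapted.
Otherwise $\hat A/\hat B$ is constant along $\hat X_1$ for $x_3>0$, so
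\[
\hat A=g(\hat\xi)\hat B,\qquad\hat\xi=C_0x_2+\beta x_3^n/n .
\]
Setting $x_3=1$ shows that $g$ is a polynomial. By homogeneity it is a monomial
of degree $m/n-1$. Because $\phi$ is normalized, $\phi_1$ has leading part
$\hat\xi$ and $\phi_{11}(0)=0$.

Apply Lemma~\ref{l:subst} with $y=t+G(\xi)$, where $G'=g/C_0$ and $G(0)=0$.
Then $J=1+G'(\phi_1)\phi_{11}$ equals $1$ at the origin. The function
$z-x_1=G(\phi_1)$ has order $m$, and its leading part is independent of $x_1$.
So $\Theta$ preserves orders. By \eqref{Xstar}, we have $B^*\circ\Theta=B/J$,
$C^*\circ\Theta=C/J$, and
\[
A^*\circ\Theta=J^{-1}X_2z=A-J^{-1}G'(\phi_1)BC .
\]
The terms of degree $m-1$ cancel, so $A^*$ has order at least $m$. This remains
true when the weight of $x_1$ is raised to $m+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:bracket}]
Let the type at $0$ be infinite. If $A=B=C=0$ at $0$, then all brackets vanish
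there. Otherwise we may assume $C(0)\ne0$.

Fix any large $m$. If $n$ is finite, Lemma~\ref{l:adapted} allows us to make
$\phi$ $m$-adapted. If $n=\infty$, use the weights $(m,m,1)$. In both cases
$x_1$ has order $m$ and each $X_j$ lowers orders by at most $1$. So all
brackets of length less than $m$ annihilate $x_1$ at $0$, and they do not span.
Since $m$ is arbitrary, the bracket condition fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Let the point in question be the origin. Consider a small box centered there,
with sides $\ell_1,\ell_2,\ell_3$, on which
\[
|A|\ell_2\ell_3+|B|\ell_1\ell_3+|C|\ell_1\ell_2\lesssim\lambda^{-1}.
\]
Shrink the box by a constant factor. The normalized phase then satisfies
$|\lambda\phi|\le\frac1{10}$ on it. Testing on the indicator functions of the
sides gives $\|T_\lambda^{\phi,\eta}\|\gtrsim(\ell_1\ell_2\ell_3)^{1/2}$.

If $A=B=C=0$ at $0$, take every $\ell_j=\lambda^{-1/3}$. This gives the lower
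bound $\lambda^{-1/2}$. Otherwise assume $C(0)\ne0$, and put
$\rho=\lambda^{-1/(k+3)}$.

If $2n>k+3$, take the sides $(\lambda^{-1/2},\lambda^{-1/2},\rho)$. This is
permissible because $|A|+|B|\lesssim\lambda^{-1/2}+\rho^{(k+1)/2}$ on that box.

If $2n\le k+3$, put $m=k+3-n$. Since the type is at least $k$,
Lemma~\ref{l:adapted} makes $\phi$ $m$-adapted after finitely many canonical
substitutions. By (R1) and Lemma~\ref{l:subst}, it suffices to bound the new
form from below. Take the sides $(\rho^m,\rho^n,\rho)$.

In each of the last two cases,
$(\ell_1\ell_2\ell_3)^{1/2}=\lambda^{-1/2}\rho^{1/2}=\lambda^{-\gamma_k}$.
\end{proof}

We record one more fact for later use.

\begin{lemma}\label{l:plane}
Suppose that $X_1(0)\ne0$, $X_2(0)\ne0$, and $\partial_3^j(A,B)(0)\ne0$ for some
$j<N$. Then the brackets of length at most $N$ span at least a plane at $0$.
\end{lemma}

\begin{proof}
If $X_3(0)\ne0$, then the three nonzero vectors $X_j(0)$ cannot all be
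parallel, since $X_j$ is orthogonal to the $j$th coordinate axis.

If $X_3(0)=0$, then $X_1(0)=C_0\partial_3\neq0$ and $n\le N$. Use the weights
$(n,n,1)$. At $0$, the $\partial_2$ component of
$(\operatorname{ad}X_1)^{n-1}X_3$ equals that of
$(\operatorname{ad}\hat X_1)^{n-1}\hat X_3$, which is
$(n-1)!\,C_0^{n-1}\beta\ne0$.
\end{proof}

\section{Phases of type zero}\label{s:zero}

Here we prove Theorem~\ref{main}(a) for $k=0$. Let $\lambda\ge1$ and
$\|f_j\|_2=1$. Since $|P|\gtrsim1$, the vector $X_1\times X_2=(BC,CA,AB)$ has
length $\gtrsim1$. After localizing and permuting coordinates, we may assume
that $|B|,|C|,|P|\gtrsim1$ on a small cube containing $\supp\eta$.

Write $x=(s,y,t)$, and let
\[
W_t(s)=\int e^{i\lambda\phi(s,y,t)}\eta(s,y,t)f_2(y)\,dy.
\]
Then $\|W_t\|_2\lesssim\lambda^{-1/2}$ by (R3). By the Cauchy--Schwarz
inequality,
\[
|T_\lambda^{\phi,\eta}(\bff)|^2\le
\iint f_3(t)\overline{f_3(t')}\,\langle W_t,W_{t'}\rangle\,dt\,dt'.
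\]
Insert a smooth dyadic partition of unity in $t'-t$. The part with
$|t'-t|\lesssim\lambda^{-1/3}$ is $O(\lambda^{-4/3})$.

Consider the part with $|t'-t|\asymp r\ge\lambda^{-1/3}$. Here $r$ is small,
because $\supp\eta$ is small. Write $\overline{W_{t'}}$ as an integral in $y'$,
and insert a smooth cutoff to $|y'-y|\le2Kr$, with $K$ a large constant.

Where $|y'-y|\ge Kr$, the $s$ derivative of $\phi(s,y,t)-\phi(s,y',t')$ is
comparable in size to $|y'-y|$, and its higher $s$ derivatives are
$O(|y'-y|)$. That region therefore contributes $O((\lambda r)^{-N})$ for every
$N$, which is negligible.

In the remaining region, substitute $y'=y+ru$ and $t'=t+rv$. We obtain
\begin{equation}\label{piece}
r^2\int e^{-i\lambda r\Psi_r}\,\zeta_r\,G_2(y,u)\,G_3(t,v)\,ds\,dy\,du\,dt\,dv,
\end{equation}
where $G_j(y,u)=f_j(y)\overline{f_j(y+ru)}$ has $L^2$ norm $r^{-1/2}$, and
\[
\Psi_r=r^{-1}\big(\phi(s,y+ru,t+rv)-\phi(s,y,t)\big).
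\]
The amplitudes $\zeta_r$ are bounded in $C^\infty$ and are supported where
$|u|\lesssim1$ and $|v|\asymp1$. The phase $\Psi_r$ is smooth up to $r=0$, with
$\Psi_0=u\phi_2+v\phi_3$.

Let $\mathcal H_r$ be the matrix of second derivatives of $\Psi_r$, with rows
indexed by $(y,u,s)$ and columns by $(t,v,s)$. If $\partial_s\Psi_0=uC+vB$
vanishes, then $(u,v)=\tau(-B,C)$ with $|\tau|\asymp1$. At such a point,
\[
\det\mathcal H_0=\det\begin{pmatrix}
\tau X_1A&A&\tau X_1C\\ A&0&C\\ \tau X_1B&B&\tau(CB_1-BC_1)
\end{pmatrix}=-\tau P,
\]
by \eqref{P} and the identity $B_2=C_3$. So there is $c>0$ such that, for small
$r$, we have $|\det\mathcal H_r|\gtrsim1$ wherever $|\partial_s\Psi_r|\le c$.

We claim that the kernel $\int e^{-i\mu\Psi_r}\zeta_r\,ds$ defines an operator
from $L^2(dt\,dv)$ to $L^2(dy\,du)$ of norm $O(\mu^{-3/2})$. Split $\zeta_r$
into boundedly many pieces with small supports. Pieces on which
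$|\partial_s\Psi_r|\ge c/2$ are negligible, by integration by parts in $s$.

For any other piece, compose the operator with its adjoint. With
$\mathbf y=(y,u)$, the resulting kernel is an integral in $(t,v,s,\sigma)$ with
phase
\[
\Psi_r(\mathbf y',t,v,s+\sigma)-\Psi_r(\mathbf y,t,v,s).
\]
The gradient of this phase in $(t,v,s)$ has size comparable to
$|\mathbf y-\mathbf y'|+|\sigma|$, and all its higher derivatives in these
variables are bounded by multiples of the same quantity. The kernel is
therefore dominated by
$\int(1+\mu|\mathbf y-\mathbf y'|+\mu|\sigma|)^{-4}\,d\sigma$. Schur's test
gives the norm $O(\mu^{-3})$, which proves the claim.

Thus \eqref{piece} is $O(r(\lambda r)^{-3/2})$. The sum over dyadic
$r\ge\lambda^{-1/3}$ is $O(\lambda^{-4/3})$. Hence
$\|T_\lambda^{\phi,\eta}\|\lesssim\lambda^{-2/3}$. \qed

\section{Nearly integrable phases}\label{s:thin}

In this section and the next two, we fix $k\ge0$ and assume that
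Theorem~\ref{main}(a) holds for this $k$. We first extend it to phases for which
all determinants may be small. Let $b$ be the Euclidean norm of the finite list
of determinants formed from brackets of length at most $k+2$.

\begin{proposition}\label{p:thin}
Let $b_0>0$. Suppose that at all points near $\supp\eta$:
\begin{enumerate}
\item[(i)] some two brackets $Z,Z'$ of length at most $k+2$ satisfy
$|Z\times Z'|\gtrsim1$;
\item[(ii)] $b\gtrsim b_0$, and each determinant, of any length, is $O(b)$;
\item[(iii)] $X_wP=O(M_k)$ for each word $w$.
\end{enumerate}
Then, uniformly in $b_0$,
\[
\|T_\lambda^{\phi,\eta}\|\lesssim\lambda^{-1/2}(\lambda b_0)^{-1/(2k+6)}.
\]
\end{proposition}

\begin{proof}
By (i), $|A|+|B|+|C|\gtrsim1$, so (R3) settles the case $\lambda b_0\le1$.
Assume $\lambda b_0\ge1$. Since $b_0\lesssim1$, errors $O(\lambda^{-1})$ are
acceptable. We work near a point $x^0$, and permute the coordinates so that
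$|C(x^0)|\gtrsim1$.

By (i), some linear combination $V$ of brackets of length at most $k+2$, with
bounded coefficients, has unit length and zero third component at $x^0$.
Interchanging $x_1$ and $x_2$ if necessary, we may assume that its second
component has absolute value $\gtrsim1$. Then
$|\det(X_1,V,\partial_1)|\gtrsim1$ at $x^0$. Hence one of these brackets, $Y$,
satisfies
\[
|\det(X_1,Y,\partial_1)|\gtrsim1\quad\text{near }x^0 .
\]

\emph{Step 1: Straightening.}
Use $(s,\sigma,\tau)\mapsto e^{\tau X_1}e^{\sigma Y}(x^0+(s,0,0))$ as a
coordinate system near $x^0$, and let $z$ be the coordinate $s$. Then
\[
X_1z=0,\qquad\partial_1z(x^0)=1,\qquad
Y^iz=0\ \text{ on }\{\tau=0\}\ \text{ for all }i\ge1 .
\]
Near $x^0$, the map $\pi_1$ is a submersion whose fibers are the integral
curves of $X_1$. So $z=y\circ\pi_1$ for a smooth function $y$.

Let $\cB$ be the ring of families of functions that are bounded in $C^\infty$
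near $x^0$. For $i\ge0$, let $\cN_i\subset\cB$ be the ideal generated by all
determinants together with $Yz,\dots,Y^iz$. Let $\cN=\bigcup_i\cN_i$. By
\eqref{leibniz}, every bracket maps $\cN_0$ into itself. Hence
$Y\cN_i\subset\cN_{i+1}$. By Cramer's rule, every bracket can be written as
\begin{equation}\label{cramer}
Z=\alpha X_1+\alpha'Y+g\,\partial_1,\qquad\alpha,\alpha'\in\cB,\quad g\in\cN_0 .
\end{equation}
Apply this to $Z=[X_1,Y]$ in the identity
\[
X_1Y^iz=YX_1Y^{i-1}z+[X_1,Y]Y^{i-1}z.
\]
Induction on $i$, starting from $X_1z=0$, gives $X_1Y^iz\in\cN_i$.

Thus, along each integral curve of $X_1$, the vector $(Yz,\dots,Y^iz)$ solves a
linear differential equation with bounded coefficients. The initial data are
zero, and by (ii) the inhomogeneous term is $O(b)$. Also $|X_1b|\lesssim b$, by
(ii) and \eqref{leibniz}, so $b$ varies by a bounded factor along the curve.
Gronwall's inequality gives $Y^iz=O(b)$. We conclude that every element of
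$\cN$ is $O(b)$, and that $X_1$ and $Y$ both preserve $\cN$.

Now make the canonical substitution given by $z$. The fields $X_1$ and
$Y-(Yz)J^{-1}\partial_1$ annihilate $z$, preserve $\cN$, and are uniformly
independent near $x^0$. They therefore span, over $\cB$, the second and third
coordinate fields of the system $(z,x_2,x_3)$. Those coordinate fields preserve
$\cN$ as well. Moreover $A^*\circ\Theta=J^{-1}X_2z$ belongs to $\cN$, by
\eqref{cramer}.

Drop the stars. On a small cube whose concentric half contains $\supp\eta$, we
now have
\begin{equation}\label{straight}
|C|\gtrsim1,\qquad\partial_2^i\partial_3^jA=O(b)\ \text{ for all }i,j\ge0,\qquad
|\partial_2b|+|\partial_3b|\lesssim b .
\end{equation}
Here $b$ is the original function, expressed in the new coordinates. By the
remark following Lemma~\ref{l:subst}, it is comparable to the corresponding
function for the new phase, and (iii) still holds. By \eqref{straight},
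$b(x)\asymp\ell(x_1)$, where $\ell(x_1)=b(x_1,x_2^0,x_3^0)$. The function
$\ell$ is Lipschitz, and $b_0\lesssim\ell\lesssim1$.

\emph{Step 2: Slabs.}
Apply (R5) to $\ell$. Put $\ell_\nu=\ell(u_\nu)$ and
$\eta_\nu=\eta\,\chi_\nu(x_1)$. Rescale the slab
$|x_1-u_\nu|\le2c\ell_\nu$ by (R4), with sides $(\ell_\nu,1,1)$ and
$s=\ell_\nu$. Then $r=1$, and
\[
(\tilde A,\tilde B,\tilde C)=(\ell_\nu^{-1}A,\,B,\,C)\circ L .
\]
These functions are bounded in $C^\infty$. Indeed, derivatives of $\tilde A$ in
$v_2,v_3$ alone are controlled by \eqref{straight}, and a derivative in $v_1$
gains a factor $\ell_\nu$. All determinants are divided by $\ell_\nu$. So
$\tilde b\asymp1$, and (iii) persists.

It follows that $\tilde M_k\gtrsim1$ on the support of $\tilde\eta_\nu$.
Otherwise, by the Arzel\`a--Ascoli theorem, there would be a limiting phase and
a point at which $b>0$ and $M_k=0$. By (iii), that point would have infinite
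type. This contradicts Proposition~\ref{p:bracket}.

Theorem~\ref{main}(a) for $k$ now gives
\begin{equation}\label{slab}
\|T_\lambda^{\phi,\eta_\nu}\|\lesssim\ell_\nu^{1/2}(\lambda\ell_\nu)^{-\gamma_k}
\lesssim\lambda^{-1/2}(\lambda b_0)^{-1/(2k+6)} .
\end{equation}

\emph{Step 3: Summation.}
We use (R6). Let $d=|u_\nu-u_\mu|$, and let $K$ be a large constant. If
$d<K\min(\ell_\nu,\ell_\mu)$, then $\ell_\mu\asymp\ell_\nu$, since $\ell$ is
Lipschitz. For each $\nu$ there are $O(1)$ such indices $\mu$, and
\eqref{slab} bounds their contribution.

Suppose $d\ge K\min(\ell_\nu,\ell_\mu)$ and, say, $\ell_\mu\le\ell_\nu$. Then
$\ell_\nu\lesssim d$. Because $c$ is small, $|x_1-x_1'|\asymp d$ for
$x\in\supp\eta_\nu$ and $x'\in\supp\eta_\mu$. In particular
$\cS_\mu\cS_\nu^*=0$. Write the phase in \eqref{HS} as
\[
\big[\phi(x_1,x_2,x_3)-\phi(x_1',x_2,x_3)\big]
+\big[\phi(x_1',x_2,x_3)-\phi(x_1',x_2,x_3')\big].
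\]
The first term has $x_2$ derivative of size comparable to $d$, and higher $x_2$
derivatives $O(d)$. By \eqref{straight}, all $x_2$ derivatives of positive
order of the second term are $O(\ell_\mu)=O(d/K)$. Integration by parts gives
$\|\cS_\mu^*\cS_\nu\|\lesssim d(\lambda d)^{-5}$.

The points $u_\mu$ are separated by $\gtrsim b_0$. So these pairs contribute at
most a constant multiple of
\[
\sum_{\mu\ne\nu}\lambda^{-1/2}(\lambda|u_\nu-u_\mu|)^{-2}
\lesssim\lambda^{-1/2}(\lambda b_0)^{-2}.\qedhere
\]
\end{proof}

\section{A local bound}

For a point $q$ and a small $\rho>0$, define
\[
a=a(q,\rho)=\rho^{k+3}+\sum_{j=0}^{k+1}\rho^{j+1}
\big(|\partial_3^jA(q)|+|\partial_3^jB(q)|\big)
\]
and $L(v)=q+(av_1,av_2,\rho v_3)$. Then $a\lesssim\rho$, and $a$ is Lipschitz in
$q$ with constant $O(\rho)$.

\begin{lemma}\label{l:box}
Suppose that $|X_1|,|X_2|\gtrsim1$ near $q$. Suppose that $\eta\circ L$ is
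bounded in $C^\infty$ and supported in a fixed ball $|v|\le R$. Then the
following hold for all sufficiently small $\rho$.
\begin{enumerate}
\item $\|T_\lambda^{\phi,\eta}\|\lesssim\lambda^{-1/2}\rho^{1/2}$. Also, on the
image under $L$ of that ball, $\pi_1$ and $\pi_2$ vary by $O(a)$.
\item If $M_{k+1}(q)\gtrsim1$, then $a^2\gtrsim\rho^{k+4}$.
\item If $M_k\circ L\gtrsim\rho$ near $\supp(\eta\circ L)$, then
\[
\|T_\lambda^{\phi,\eta}\|\lesssim
\lambda^{-1/2}\rho^{1/2}(\lambda\rho^{k+4})^{-1/(2k+6)}
=\lambda^{-1/2}(\lambda\rho)^{-1/(2k+6)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (R4) with $s=a^2$, so that $r=\rho$. Then
\[
(\tilde A,\tilde B,\tilde C)=(\rho a^{-1}A,\ \rho a^{-1}B,\ C)\circ L.
\]
Let $A^0,B^0$ be the Taylor polynomials of degree $k+1$ at $v_3=0$ of
$\tilde A(0,0,v_3)$ and $\tilde B(0,0,v_3)$. A derivative of $\tilde A$ or
$\tilde B$ that involves $v_1$ or $v_2$ is $O(\rho)$. A derivative of order at
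least $k+2$ in $v_3$ is $O(\rho^{k+3}/a)$. Hence, in $C^\infty$ on bounded
sets,
\begin{equation}\label{taylor}
(\tilde A,\tilde B)=(A^0,B^0)+O(\rho+\rho^{k+3}/a).
\end{equation}
By the definition of $a$,
\begin{equation}\label{coeffs}
\sum_{j\le k+1}\big(|\partial_3^jA^0(0)|+|\partial_3^jB^0(0)|\big)=1-\rho^{k+3}/a .
\end{equation}
So $\tilde\phi$ is bounded in $C^\infty$. Since $a\lesssim\rho$, we also have
$|\tilde X_1|,|\tilde X_2|\gtrsim1$.

Now (R3) gives
$\|T_\lambda^{\phi,\eta}\|\lesssim a\rho^{1/2}(\lambda a^2)^{-1/2}$. The bound
$|A|+|B|\lesssim a/\rho$ on the box gives the rest of (1).

Put $b_0=\rho^{k+4}a^{-2}$. By (R4),
\begin{equation}\label{scaledP}
\tilde X_w\tilde P=\rho^{|w|+3}a^{-2}(X_wP)\circ L .
\end{equation}
The left side is bounded. Under the hypothesis of either (2) or (3), it follows
that $b_0\lesssim1$. This proves (2).

For (3), we check the hypotheses of Proposition~\ref{p:thin} for $\tilde\phi$.
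Since $b_0\lesssim1$, we have $\rho^{k+3}/a\lesssim\rho$. By \eqref{taylor} and
\eqref{coeffs}, it follows that
$\sum_{j\le k+1}|\partial_3^j(\tilde A,\tilde B)|\gtrsim1$ for $|v|\le2R$.
Lemma~\ref{l:plane} then gives (i). The bound is uniform because only a compact
set of finite jets is involved.

By \eqref{scaledP}, $\tilde M_k\gtrsim b_0$, while
$\tilde X_w\tilde P=O(b_0)$ for $|w|>k$. This gives (iii).

For $|w|\le k$, the function $\tilde X_w\tilde P$ is a sum of determinants of
length at most $k+4$. Their entries have length at most $k+2$, so
$\tilde b\gtrsim\tilde M_k\gtrsim b_0$. A determinant containing a longer
bracket has length at least $k+5$, and so is $O(b_0)$ by (R4). This gives (ii).

Proposition~\ref{p:thin} yields the bound
$a\rho^{1/2}(\lambda a^2)^{-1/2}(\lambda a^2b_0)^{-1/(2k+6)}$, which is (3).
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:induction}

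It remains to deduce part (a) for $k+1$ from part (a) for $k$. Assume
$M_{k+1}\gtrsim1$ on $\supp\eta$. We may suppose that $\lambda$ is large and
that $\supp\eta$ has diameter at most $\eps$. Here $\eps$ is a small constant
depending only on the bounds for $\phi$ and the lower bound for $M_{k+1}$. If
$M_k\ge\eps$ on $\supp\eta$, the induction hypothesis gives more than is
needed.

Otherwise, choose $x^0\in\supp\eta$ with $M_k(x^0)<\eps$. There is a word $w$ of
length $k$ such that $F=X_wP$ satisfies $|X_iF(x^0)|\gtrsim1$ for some $i$.
Since $X_1+X_2+X_3=0$, this holds for at least two indices $i$. After a
permutation of the coordinates,
\[
|X_1F|\gtrsim1\quad\text{and}\quad|X_2F|\gtrsim1
\]
on a neighborhood of $x^0$ whose size is independent of $\eps$. Also
$|F|\lesssim\eps$ on $\supp\eta$.

By \eqref{contract}, $(\pi_1,F)$ and $(\pi_2,F)$ are local diffeomorphisms. So
$\pi_1$ and $\pi_2$ are both bi-Lipschitz on the surface $\Sigma=\{F=0\}$ near
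$x^0$.

Let $\rho_0=\lambda^{-1/(k+4)}$. Using smooth functions of $F/\rho$, write
$\eta=\sum_\rho\eta^\rho$, where $\rho=2^j\rho_0\lesssim\eps$ and $j\ge0$. We
arrange that $|F|\le2\rho$ on $\supp\eta^\rho$, and that $|F|\ge\rho/2$ there
if $\rho>\rho_0$. We shall prove that
\begin{equation}\label{shell}
\|T_\lambda^{\phi,\eta^\rho}\|\lesssim\lambda^{-1/2}(\lambda\rho)^{-1/(2k+6)} .
\end{equation}
These bounds form a geometric series. Its sum is comparable to
\[
\lambda^{-1/2}(\lambda\rho_0)^{-1/(2k+6)}=\lambda^{-1/2}\rho_0^{1/2}
=\lambda^{-\gamma_{k+1}}.
\]
So \eqref{shell} will complete the proof.

\emph{Decomposition into boxes.}
Since $X_1F=C\partial_3F-B\partial_2F$, one of two cases holds near $x^0$. In
the first, $|\partial_3F|\gtrsim1$, and we parametrize $\Sigma$ by
$u=(x_1,x_2)$. In the second, $|B|\gtrsim1$ and $|\partial_2F|\gtrsim1$. Then
$a\asymp\rho$, and we parametrize $\Sigma$ by $u=(x_1,x_3)$.

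Let $q(u)\in\Sigma$ be the point with parameter $u$. Apply (R5) to
$\ell(u)=a(q(u),\rho)$, and put
\[
q_\nu=q(u_\nu),\qquad a_\nu=a(q_\nu,\rho),\qquad\eta_\nu=\eta^\rho\chi_\nu(u).
\]
Let $L_\nu$ be the affine map associated with $q_\nu$ and $\rho$. Since
$F(q_\nu)=0$ and $a_\nu\lesssim\rho$, the functions $\rho^{-1}F\circ L_\nu$ are
bounded in $C^\infty$ on bounded sets. In both cases, therefore,
$\eta_\nu\circ L_\nu$ is bounded in $C^\infty$. It is supported in a ball whose
radius is independent of $\eps$.

If $\rho>\rho_0$, then $M_k\circ L_\nu\ge|F\circ L_\nu|\gtrsim\rho$ near that
support, so Lemma~\ref{l:box}(3) applies. If $\rho=\rho_0$, we use
Lemma~\ref{l:box}(1) instead. Either way, each $T_\lambda^{\phi,\eta_\nu}$
satisfies the bound in \eqref{shell}. By Lemma~\ref{l:box}(2),
\[
a_\nu\gtrsim a_*:=\rho^{(k+4)/2},\qquad\text{and}\qquad
\lambda a_*^2=\lambda\rho^{k+4}\ge1 .
\]

\emph{Summation.}
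We again use (R6). Let $d=|q_\nu-q_\mu|$, and let $K$ be a large constant
independent of $\eps$. Suppose first that $d<K(a_\nu+a_\mu)$. Since
$|a_\nu-a_\mu|\lesssim\rho d$ and $\rho\lesssim\eps$, we have
$a_\mu\asymp a_\nu$ if $\eps$ is small. For each $\nu$ there are then $O(1)$
such indices $\mu$, and their contribution is acceptable.

Suppose $d\ge K(a_\nu+a_\mu)$, and let $\underline a=\min(a_\nu,a_\mu)$. By
Lemma~\ref{l:box}(1) and the bi-Lipschitz property of $\pi_2|_\Sigma$, the
images of $\supp\eta_\nu$ and $\supp\eta_\mu$ under $\pi_2$ are at distance
$\gtrsim d$. The points $x,x'$ in \eqref{HS} have the same second coordinate.
Hence $|\phi_2(x)-\phi_2(x')|\gtrsim d$.

The higher $x_2$ derivatives of the phase in \eqref{HS} are bounded. The
amplitude is a bump function adapted to an interval of length
$O(\underline a)$, and $\underline a\le d$. Integration by parts bounds the
integral by $O(\underline a(\lambda\underline a d)^{-7})$. Since
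$m_\nu\lesssim\rho a_\nu$,
\[
\|\cS_\mu^*\cS_\nu\|\lesssim\rho d\,\underline a(\lambda\underline a d)^{-7}
\lesssim\rho\lambda^{-1}(\lambda a_*d)^{-6}.
\]
The same argument with $\pi_1$ gives the same bound for $\cS_\mu\cS_\nu^*$.

The points $q_\mu$ lie on a two-dimensional surface and are separated by
$\gtrsim a_*$. The sum over $\mu$ of the square roots of these bounds is
therefore
\[
\lesssim\lambda^{-1/2}\rho^{1/2}(\lambda a_*^2)^{-3}
\le\lambda^{-1/2}\rho^{1/2}(\lambda\rho^{k+4})^{-1/(2k+6)}.
\]
This proves \eqref{shell}, and with it the theorem. \qed

\section{Completion of the remaining proofs}

We use Nagano's theorem \cite{Nagano}. Given a Lie algebra of analytic vector
fields, through each point there passes an analytic submanifold, called a leaf,
whose tangent space at each of its points is the span of the algebra. By
Proposition~\ref{p:bracket}, the leaf through a point of infinite type has
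dimension at most $2$.

\begin{proof}[Proof of Corollary~\ref{c:christ}]
Since $ABC\ne0$, the fields $X_1$ and $X_2$ are independent. So the leaf through
a point of infinite type would be a surface. No coordinate could be constant on
it, because $X_2x_1=A$, $X_3x_2=B$ and $X_1x_3=C$. Lemma~\ref{l:rankone} would
then make $\phi$ rank one degenerate.

Hence the type is finite on the cube. By upper semicontinuity it has a maximum
$k$ there, and it is at most $k$ in a neighborhood of the cube. Apply
Theorem~\ref{main}(a) with $\eta=1$ on the cube and each $f_j$ supported in
$[0,1]$. Optimality follows from part (b) and (R1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:p}]
By interpolation with (R3), it suffices to treat $p=\infty$. We work in a small
cube $Q$ centered at $0$, on which $C\ne0$. By (R1), we may take $\eta$ to be a
product of functions of single coordinates.

Suppose first that $A\equiv0$ on $Q$, so that
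$\phi=\alpha(x_1,x_2)+\beta(x_1,x_3)$. Then $B\not\equiv0$. For otherwise
Lemma~\ref{l:rankone} would make $\phi$ rank one degenerate on the plane
$x_1=x_2$. An oscillatory integral operator on $L^2(\R)$ with analytic phase
$\beta$ and $\beta_{13}\not\equiv0$ has norm $O(\lambda^{-\delta})$ for some
$\delta>0$ \cite{PS}. Applying the Cauchy--Schwarz inequality in $x_1$, and
then (R3), gives
\[
|T_\lambda^{\phi,\eta}(\bff)|\lesssim
\lambda^{-\frac12-\delta}\|f_1\|_\infty\|f_2\|_2\|f_3\|_2 .
\]
The case $B\equiv0$ is symmetric.

Now assume $A\not\equiv0$ and $B\not\equiv0$. Shrink $Q$ so that, for each
$c\ne0$, $A$ does not vanish identically on a slice $Q\cap\{x_1=c\}$, and $B$
does not vanish identically on a slice $Q\cap\{x_2=c\}$. We claim that every
point of infinite type near $0$ lies in $\{x_1x_2=0\}$.

Let $H\subset Q$ be a connected analytic surface tangent to every $X_j$. Since
$X_1x_3=C\ne0$, the coordinate $x_3$ is not constant on $H$. By
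Lemma~\ref{l:rankone}, either $x_1$ or $x_2$ is constant on $H$. If $x_1=c$ on
$H$, then $A=X_2x_1$ vanishes on $H$, and so $c=0$. The other case is similar.
Thus $H\subset\{x_1x_2=0\}$, which proves the claim for leaves of dimension
$2$.

There are no leaves of dimension $0$. On a leaf of dimension $1$, the field
$X_3$ is parallel to $X_1$ and annihilates $x_3$, so it vanishes. The leaf is
then parallel to the $x_3$ axis and lies over
\[
\Gamma=\{(x_1,x_2):A=B=0\text{ for all }x_3\}.
\]
This is a proper analytic subset of a square. So near the origin,
$\Gamma\setminus\{0\}$ is a finite union of analytic arcs. The cylinder over
each arc is a surface $H$ of the kind just treated. This proves the claim.

The ring of analytic germs at $0$ is Noetherian. So for some $k$, each $X_wP$
with $|w|=k+1$ is an analytic linear combination of those with $|w|\le k$, in a
neighborhood of $0$. By differentiation, the same holds for all longer words in
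that neighborhood. There, the zeros of $M_k$ are exactly the points of infinite
type. \L ojasiewicz's inequality \cite{Loj} states that an analytic function
locally dominates a power of the distance to its zero set. Applied to
$\sum_{|w|\le k}(X_wP)^2$, it gives $M_k\gtrsim|x_1x_2|^N$ near $0$, for some
$N$.

Let $\|f_j\|_\infty\le1$. Put $\delta=\lambda^{-\kappa}$ with $\kappa>0$ small,
and put $\rho=\delta^{2N+1}$. By (R3), the parts of $f_1$ and $f_2$ supported in
$[-\delta,\delta]$ contribute $O(\lambda^{-1/2}\delta^{1/2})$. Remove these
parts, and cut each $f_j$ into pieces supported on intervals of length
$\rho^{k+3}$.

This produces $O(\rho^{-3k-9})$ cubes. Within distance $O(\rho)$ of each one,
$M_k\gtrsim\delta^{2N}\ge\rho$ if $\lambda$ is large. Let $q$ be the center of
such a cube. Since $a(q,\rho)\ge\rho^{k+3}$, we may multiply $\eta$ by
$\chi\circ L^{-1}$ without changing the cube's contribution. Here $\chi$ is a
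fixed cutoff function equal to $1$ on $[-1,1]^3$. Lemma~\ref{l:box}(3) now gives
\[
|T_\lambda^{\phi,\eta}(\bff)|\lesssim\lambda^{-1/2}
\big(\delta^{1/2}+\rho^{-3k-9}(\lambda\rho)^{-1/(2k+6)}\big).
\]
For small $\kappa$, this is $O(\lambda^{-\gamma})$ with $\gamma>\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:web}]
Localize, and choose coordinates in which the three functions are $x_1$, $x_2$
and $\varphi$. The curvature is then a nonvanishing multiple of
$\partial_1\partial_2\log|\partial_2\varphi/\partial_1\varphi|$. Let
$\phi=x_3\varphi$. On functions of $(x_1,x_2)$, the fields $X_1$ and $X_2$ act
as nonvanishing multiples of $\partial_2$ and $\partial_1$. By \eqref{Pweb}, the
type at a point with $x_3\ne0$ is therefore the order of vanishing of the
curvature.

We follow the reduction in \cite[\S14]{Christ}. Suppose that $\widehat{f_3}$ is
supported where $|\xi|\asymp\lambda\ge1$. By Fourier inversion, the integral is
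a constant multiple of $\lambda^{1/2}T_\lambda^{\phi,\eta'}(f_1,f_2,g)$. Here
$g(t)=\lambda^{1/2}\widehat{f_3}(\lambda t)$, and $\eta'$ is $\eta$ times a
cutoff to $|x_3|\asymp1$. Theorem~\ref{main}(a) bounds it by a constant times
$\lambda^{-s}\prod_j\|f_j\|_2$.

Since $\partial_1\varphi\ne0$, integration by parts in $x_1$ shows that
frequencies of $f_1$ not comparable to $\lambda$ contribute only
$O(\lambda^{-N}\prod_j\|f_j\|_2)$. Summing over dyadic $\lambda$ with the
Cauchy--Schwarz inequality proves the estimate. The low frequencies of $f_3$
are controlled trivially.

Conversely, the same identity shows that the estimate with exponent $s'$
implies $\|T_\lambda^{\phi,\eta'}\|\lesssim\lambda^{-\frac12-s'}$.
Theorem~\ref{main}(b) then forces $s'\le s$.
\end{proof}

\section{Remarks}

\noindent(1)\ The condition $M_k>0$ on $\supp\eta$ is open in $\phi$. So the
bound in Theorem~\ref{main}(a) is stable under small smooth perturbations of the
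phase. This contrasts with the instability of the optimal $L^\infty$ exponent
exhibited in \cite[\S2]{Christ}.

\medskip
\noindent(2)\ Suppose that $A,B,C$ have no common zero in $\supp\eta$, and that
$\eta\neq0$ at some point of infinite type. By (R3) and Theorem~\ref{main}(b),
the optimal $L^2$ exponent is exactly $\frac12$. If $\eta\ne0$ at a common zero
of $A,B,C$, the exponent is at most $\frac12$, and we do not determine it.

\medskip
\noindent(3)\ Theorem~\ref{main} implies \eqref{ineq} with $\gamma=\gamma_k$ for
all $p\ge2$. We make no claim of optimality for $p>2$. In particular, the
optimal exponent for bounded functions, which is the subject of
\cite[Question 1.1]{Christ}, is not determined here.

\begin{thebibliography}{99}

\bibitem{Christ} M.~Christ, \emph{On trilinear oscillatory integral
inequalities and related topics}, arXiv:2007.12753.

\bibitem{CDR} M.~Christ, P.~Durcik, and J.~Roos, \emph{Trilinear smoothing
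inequalities and a variant of the triangular Hilbert transform},
arXiv:2008.10140.

\bibitem{CLTT} M.~Christ, X.~Li, T.~Tao, and C.~Thiele, \emph{On multilinear
oscillatory integrals, nonsingular and singular}, Duke Math. J. 130 (2005).

\bibitem{DSY} Y.~Deng, Z.~Shi, and D.~Yan, \emph{$L^2$ estimates of trilinear
oscillatory integrals of convolution type on $\R^2$}, arXiv:2108.04762.

\bibitem{GX} P.~T.~Gressman and L.~Xiao, \emph{Maximal decay inequalities for
trilinear oscillatory integrals of convolution type}, arXiv:1511.05233.

\bibitem{H73} L.~H\"ormander, \emph{Oscillatory integrals and multipliers on
$FL^p$}, Ark. Mat. 11 (1973).

\bibitem{Hbook} L.~H\"ormander, \emph{The Analysis of Linear Partial
Differential Operators}, I--IV, Springer, 1983--1985.

\bibitem{HL} M.~Hsu and F.~Y.-H.~Lin, \emph{Smoothing inequalities for
corner-type bilinear averages: geometric characterization and applications},
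arXiv:2410.15791.

\bibitem{Li} X.~Li, \emph{Bilinear Hilbert transforms along curves, I: The
monomial case}, Anal. PDE 6 (2013).

\bibitem{Loj} S.~\L ojasiewicz, \emph{Sur le probl\`eme de la division}, Studia
Math. 18 (1959).

\bibitem{Nagano} T.~Nagano, \emph{Linear differential systems with
singularities and an application to transitive Lie algebras}, J. Math. Soc.
Japan 18 (1966).

\bibitem{NSW} A.~Nagel, E.~M.~Stein, and S.~Wainger, \emph{Balls and metrics
defined by vector fields, I: Basic properties}, Acta Math. 155 (1985).

\bibitem{PS} D.~H.~Phong and E.~M.~Stein, \emph{The Newton polyhedron and
oscillatory integral operators}, Acta Math. 179 (1997).

\bibitem{Seeger} A.~Seeger, \emph{Radon transforms and finite type conditions},
J. Amer. Math. Soc. 11 (1998).

\bibitem{Stein} E.~M.~Stein, \emph{Harmonic Analysis}, Princeton University
Press, 1993.

\bibitem{TW} T.~Tao and J.~Wright, \emph{$L^p$ improving bounds for averages
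along curves}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Var} A.~N.~Varchenko, \emph{Newton polyhedra and estimation of
oscillating integrals}, Funct. Anal. Appl. 10 (1976).

\bibitem{Xiao} L.~Xiao, \emph{Sharp estimates for trilinear oscillatory
integrals and an algorithm of two-dimensional resolution of singularities},
arXiv:1311.3725.

\end{thebibliography}

\end{document}
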